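\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Co}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\H}{\operatorname{H}}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ev}{ev}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0mm}%
{-\baselineskip}{-0.5em}{\normalfont\normalsize\bfseries}}
\makeatother
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\numberwithin{equation}{subsection}

\title{Counting the isolated curves on a general quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

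\begin{document}
\addtocounter{section}{-1}
\maketitle

\begin{abstract}
Let $X$ be a general quintic threefold and let $N(d)$ be the number of smooth,
connected, infinitesimally rigid curves of degree $d$ on $X$. It is shown that
$\log N(d)$ lies between constant multiples of $d^{3/2}$ and $d^{3/2}\log d$.
Thus the number of actual curves grows with the exponent $3/2$ which black hole
entropy predicts for virtual counts. The same holds for general complete
intersections of types $(4,2)$, $(3,3)$ and $(3,2,2)$.
\end{abstract}

\section{Introduction}

\subsection{}Suppose $X\subset\PP^r$ is a smooth threefold with trivial canonical
bundle. Call a curve $C\subset X$ \emph{isolated} if it is smooth and connected and
\[
\H^0(C,\N_{C/X})=0 .
\]
Then $\H^1(C,\N_{C/X})=0$ as well, so $C$ follows each small deformation of $X$ in
exactly one way. Let $N(d,g)$ be the number of isolated curves of degree $d$ and
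genus $g$, and let $N(d)=\sum_gN(d,g)$. These numbers are finite. Our aim is to find
how fast they grow.

\begin{thm}\label{thm:main}
Let $X$ be a general quintic threefold, or a general complete intersection threefold
of type $(4,2)$, $(3,3)$ or $(3,2,2)$. There is an absolute constant $a$ such that,
for every $d\ge1600^2$,
\[
\exp\bigl(10^{-7}d^{3/2}\bigr)\le N(d)\le\exp\bigl(a\,d^{3/2}\log d\bigr).
\]
The upper bound holds, with $a$ depending on $X$, for every smooth projective
threefold with trivial canonical bundle.
\end{thm}

\subsection{}Earlier work on isolated curves has mostly concerned their existence.
Clemens \cite{Cl} and Katz \cite{Ka} obtained rational ones on the general quintic by
deforming a nodal quintic which contains a K3 surface. Clemens and Kley \cite{CK}
identified the obstruction sheaf of a family of curves on a nodal threefold with a
sheaf of logarithmic differentials, and computed the virtual number of members which
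survive a deformation. Building on this, Knutsen \cite{Kn2} and Yu \cite{Yu} found
isolated curves of genus up to $29$. Zahariuc \cite{Za} constructed rigid stable maps
of every genus to the quintic, and Ran \cite{Ra} proved that $N(d,g)\ge1$ for the
quintic whenever $d>24(g+1)$.

The exponent $3/2$ comes from physics. The entropy of five-dimensional black holes
predicts that the logarithm of a suitable count of curves of degree $d$, all genera
taken together, grows like $d^{3/2}$, whereas for the genus zero invariants it grows
like $d$. See Vafa \cite{Va} and Katz, Klemm and Vafa \cite{KKV}, and
\cite{HKMT,AKP} for numerical evidence. Theorem~\ref{thm:main} shows that smooth
curves, each counted once, already exhibit this exponent. We know of no earlier
superexponential lower bound for $N(d)$.

\medskip

Our count is not virtual, and it does not prove the prediction for the
Gopakumar--Vafa invariants, which involve signs and receive contributions from other
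components of the Hilbert scheme. It does not address Clemens' finiteness conjecture.
We have not been able to remove the factor $\log d$, and the construction as given
does not cover the type $(2,2,2,2)$.

\medskip

The plan is as follows. In \S\ref{sec:gen} we give a criterion for a nodal curve on a
threefold $X_0$ to deform to an isolated curve on a nearby threefold. In
\S\ref{sec:pencils} we choose $X_0$ to carry two pencils of K3 surfaces. The members of
the first pencil will contain curves moving in large linear systems. The members of
the second contain rigid rational curves of all large degrees. We restrict the motion
of a curve of the first kind by attaching it to the rational curves at many points,
and the logarithmic obstruction removes the remaining parameters. About $\sqrt d$
curves, each attached at about $d$ points, give $\exp(cd^{3/2})$ configurations.

The main difficulty is that the points of attachment must be taken from a finite set
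which we cannot move, so that general position is not available. It is overcome in
\S\ref{sec:interp}, whose Proposition~\ref{prop:circuit} is the key result. The lower
bound is proved in \S\ref{sec:lower} and the upper bound in \S\ref{sec:upper}. In
\S\ref{sec:appl} we deduce Theorem~\ref{thm:main} and two consequences concerning the
genus.

\subsection{Conventions and Notation}We work over $\Co$. \emph{General} means outside
a proper Zariski closed set, which may depend on $d$, and \emph{very general} means
outside a countable union of such sets. Curves are projective. The point of a Hilbert
scheme corresponding to $Y$ is written $\{Y\}$. The hyperplane class is $H$, and
$\PP(V)$ is the space of lines in $V$.

If $V$ is a space of sections of a line bundle and $D$ is a finite set of points,
$V(-D)$ is the subspace vanishing on $D$. We say that $D$ is \emph{independent} for
$V$ if evaluation $V\to\Co^D$ is surjective, and a \emph{basis} for $V$ if it is
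bijective. We say that $D$ is a \emph{circuit} for $V$ if the removal of any one point
leaves a basis. In that case the evaluations at the points of $D$ satisfy a single
linear relation, and all its coefficients are non-zero.

\subsection{Acknowledgments}The use of K3 surfaces in nodal threefolds is due to
Clemens \cite{Cl}. Lemma~\ref{lem:log} is an explicit form of the logarithmic
description of obstructions in \cite{CK}, and the passage from a simple zero of the
obstruction to an isolated curve is as in \cite{Kn2}. We reprove both, since our curves
do not satisfy the unobstructedness hypothesis of those papers. The treatment of nodes
in Proposition~\ref{prop:glue} follows the method of Hartshorne and Hirschowitz
\cite{HH}. Genus bounds of order $d^{3/2}$, as in Lemma~\ref{lem:genus}, are familiar
from the study of normal bundles of space curves \cite{EH}.

\section{Generalities}\label{sec:gen}

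\subsection{}\label{ss:setup}Let $P\subset\PP^r$ be a smooth fourfold with
$\omega_P\cong\O_P(-b)$. Let $G$ and $\Phi$ be forms of degree $b$, and set
\[
X_t:=\{G+t\Phi=0\}\subset P .
\]
Fix a nowhere vanishing $3$-form on the smooth locus $X_0^\circ$ of $X_0$. If
$Y\subset X_0^\circ$ is a nodal curve, its normal bundle $\N_Y:=\N_{Y/X_0}$ has rank
two and determinant $\omega_Y$, so that
\begin{equation}\label{eq:serre}
\H^1(\N_Y)\cong\H^0(\N_Y)^\vee .
\end{equation}
The obstruction to extending $Y$ to first order in $t$ is the image
$\ob(Y)\in\H^1(\N_Y)$ of $\Phi$ under the connecting map of
\begin{equation}\label{eq:normal}
0\to\N_Y\to\N_{Y/P}\to\O_Y(b)\to0 .
\end{equation}
On a smooth open subset $M\subset\Hilb X_0$ parameterizing such curves, the spaces
$\H^1(\N_Y)$ form a vector bundle and $\ob$ is a section of it. By \eqref{eq:serre} we
may regard $\ob$ as a $1$-form on $M$.

\begin{lem}\label{lem:zero}
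Suppose $\ob$ has a simple zero at $\{Y\}\in M$. Then $Y$ extends to a flat family
$Y_t\subset X_t$ over a disk, and $\H^0(\N_{Y_t/X_t})=0$ for small $t\ne0$.
\end{lem}

\subsection{Proof:}By obstruction theory \cite[\S I.2]{Ko}, the relative Hilbert scheme
is cut out near $\{Y\}$ by $h^1(\N_Y)$ equations in a neighborhood of the origin in
$\H^0(\N_Y)\times\Co$. Its fiber $M$ at $t=0$ is smooth of dimension $h^0(\N_Y)$. So
the ambient germ is $M\times\Co$ and the equations have the form $t\,\kappa(m,t)=0$,
where $\kappa$ has $\dim M$ components.

A point of $M$ with values in an Artin ring $A$ extends over $A[t]/(t^2)$ exactly when
$\kappa(\cdot,0)$ vanishes on it, and also exactly when $\ob$ does. Hence
$\kappa(\cdot,0)$ has a simple zero at $\{Y\}$. By the implicit function theorem, the
fiber at small $t\neq0$ is one reduced point, depending holomorphically on $t$.\qed

\subsection{}\label{ss:glue}Let $C$ and $Z$ be smooth, possibly disconnected curves in
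$X_0^\circ$ which meet in a finite set $B$, with distinct tangents at each point of
$B$. For $p\in B$, evaluation gives a linear functional
\[
\epsilon_p\colon\H^0(\N_C)\to T_pX_0/(T_pC+T_pZ)\cong\Co .
\]
We make the following assumptions.
\begin{enumerate}
\item[(i)] $\H^0(\N_Z)=0$, and $\Hilb X_0$ is smooth at $\{C\}$. We write $\eta$ for
the $1$-form $\ob$ near $\{C\}$.
\item[(ii)] The $\epsilon_p$ are linearly independent, and $\{C\}$ lies on a smooth
subvariety $M\subset\Hilb X_0$ of codimension $|B|$ whose members all contain $B$.
\item[(iii)] The $1$-form $\eta|_M$ has a simple zero at $\{C\}$, and at that point
$\eta=\sum_{p\in B}u_p\epsilon_p$ with every $u_p\ne0$.
\end{enumerate}

\begin{prop}\label{prop:glue}
Under these assumptions, $Y=C\cup Z$ extends to a flat family $Y_t\subset X_t$ such
that $Y_t$ is smooth and $\H^0(\N_{Y_t/X_t})=0$ for small $t\ne0$.
\end{prop}

\subsection{Proof:}Let $T^1_p\cong\Co$ be the space of first-order deformations of the
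node $p$, and let $\N'$ be the kernel of the surjection $\N_Y\to\bigoplus_pT^1_p$.
Restriction to the two curves gives an exact sequence
\[
0\to\N'\to\N_C\oplus\N_Z\to\bigoplus_{p\in B}T_pX_0/(T_pC+T_pZ)\to0 .
\]
Since $\N_Z$ has no cohomology, (ii) yields
\[
\H^0(\N')=\bigcap_p\ker\epsilon_p=T_{\{C\}}M,\qquad
\H^1(\N')\cong\H^1(\N_C)\cong\H^0(\N_C)^\vee .
\]

We compute the connecting map $\partial\colon\bigoplus T^1_p\to\H^1(\N')$. Take
coordinates at $p$ in which $C$ is the $z_1$-axis and $Z$ is the $z_2$-axis. The local
section $(z_1z_2,z_3)\mapsto(1,0)$ of $\N_Y$ generates $T^1_p$, and on $C$ it is the
meromorphic normal field $z_1^{-1}\partial/\partial z_2$. The residue of its product
with $v\in\H^0(\N_C)$ is a non-zero multiple of the $z_3$-component of $v(p)$. So
$\partial$ maps $T^1_p$ onto $\Co\epsilon_p$. In particular $\partial$ is injective, and
\[
\H^0(\N_Y)=T_{\{C\}}M,\qquad\H^1(\N_Y)\cong(T_{\{C\}}M)^\vee .
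\]
The same holds at nearby points of $M$. Thus $C'\mapsto C'\cup Z$ identifies $M$ near
$\{C\}$ with a neighborhood of $\{Y\}$ in $\Hilb X_0$.

The kernel of $\N_{Y/P}\to\bigoplus T^1_p$ is the image of the tangent bundle of $P$.
It surjects onto $\O_Y(b)$ because $X_0$ is smooth along $Y$. Therefore $\Phi$ defines
a class $\ob'\in\H^1(\N')$, which maps to $\ob(Y)$ in $\H^1(\N_Y)$ and to $\eta$ in
$\H^1(\N_C)$. It follows that the obstruction section near $\{Y\}$ is $\eta|_M$, and
Lemma~\ref{lem:zero} provides the family $Y_t$.

The derivative of this family is a section of $\N_{Y/P}$ lifting $-\Phi$. Let
$\tau\in\bigoplus T^1_p$ be its image. Subtracting from it local lifts of $-\Phi$ which
vanish in $\bigoplus T^1_p$, we get local lifts of $\tau$ to $\N_Y$, and these show that
$\partial\tau=\pm\ob'$. By (iii), every component of $\tau$ is non-zero. So every node
is smoothed.\qed

\section{Threefolds with two K3 pencils}\label{sec:pencils}

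\subsection{}\label{ss:pencils}Fix one of the four types in Theorem~\ref{thm:main}, and
let $b\geq3$ be its largest degree. Let $P\subset\PP^r$ be defined by forms
$G_2,\dots,G_{r-3}$ of the remaining degrees; for the quintic, $P=\PP^4$. Let $w,x,y$
be three of the coordinates, and define $X_0\subset P$ by
\[
G:=wQ+xyK,\qquad\deg Q=b-1,\quad\deg K=b-2 .
\]
For $\lambda\in\Co^*$ we have
\begin{equation}\label{eq:G}
G=(w-\lambda x)Q+x(\lambda Q+yK).
\end{equation}
Inside $P$, set
\[
S_\lambda:=\{w-\lambda x=\lambda Q+yK=0\},\qquad\Xi:=\{w=x=Q=yK=0\}.
\]
Then $\Xi=S_\lambda\cap\{x=Q=0\}$, and $S_\lambda\setminus\Xi$ is the fiber over
$\lambda$ of the morphism
\[
\pi=(w:x)=(-yK:Q)\colon X_0\setminus\Xi\to\PP^1 .
\]
If $S_\lambda$ is a smooth surface, it is a complete intersection K3 surface, and by
\eqref{eq:G} it meets the singular locus of $X_0$ exactly in $\Xi$. Exchanging $x$ and
$y$ gives a second pencil $S'_\mu$, with $\Xi'$ and $\pi'$.

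Write $2\gamma-2$ for the degree of these surfaces and put $k:=\gamma+2$. For general
forms, $P$ is smooth, $\Xi$ is finite and reduced, and
$\Xi\setminus\Xi'=\{w=x=Q=K=0\}$ misses the hyperplane $y=0$. The numbers are:
\[
\begin{array}{c|cccc}
\text{type}&(5)&(4,2)&(3,3)&(3,2,2)\\ \hline
\gamma&3&4&4&5\\
|\Xi|&16&18&12&16\\
|\Xi\setminus\Xi'|&12&12&6&8
\end{array}
\]
So for general forms we may fix a set $\Theta\subset\Xi\setminus\Xi'$ of $k$ points.

Call a line bundle $L$ on a smooth member $S$ of either pencil \emph{transverse} if it
does not extend to the first-order deformation of $S$ in that pencil. If $L$ is
transverse and $C\in|L|$ is smooth, connected and contained in $X_0^\circ$, then
\begin{equation}\label{eq:trans}
\H^0(\N_C)=\H^0(\N_{C/S}).
\end{equation}
Indeed, the morphism defining the pencil is constant on any first-order deformation of
$C$. If its value moved, then $L=\O_S(C)$ would extend. In particular, $|L|$ and
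$\Hilb X_0$ coincide near $\{C\}$.

\begin{lem}\label{lem:rational}
Let $Q,K,G_2,\dots,G_{r-3}$ be very general. For every $e\ge3$ there are
$\mu_e\in\Co^*$ and a smooth rational curve $Z_e\subset S'_{\mu_e}\setminus\Xi'$ of
degree $e$ such that:
\begin{enumerate}
\item $S'_{\mu_e}$ is smooth, with Picard group $\Z H\oplus\Z Z_e$;
\item $\O(Z_e)$ is transverse, and hence $\H^0(\N_{Z_e})=0$;
\item $x$ and $y$ span a Lefschetz pencil both on $S'_{\mu_e}$ and on $Z_e$.
\end{enumerate}
Symmetrically, there are curves $R_e\subset S_{\lambda_e}\setminus\Xi$ with the same
properties.
\end{lem}

\subsection{Proof:}By theorems of Mori and Oguiso (see \cite[Thm.~1.1]{Kn1}) there is a
smooth complete intersection K3 surface
$\Sigma=\{T_1=\dots=T_{r-3}=0\}\subset\PP^{r-1}$ of the required type, with
$\deg T_1=b-1$, which contains a smooth rational curve $Z$ of degree $e$ and has
$\Pic\Sigma=\Z H\oplus\Z Z$. Take $x,y$ to be general linear forms on $\PP^{r-1}$, so
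that (3) holds, and adjoin the coordinate $w$. With general forms $K,Q_i$ on
$\PP^{r-1}$, put
\[
Q=T_1-xK+(w-y)Q_1,\qquad G_i=T_i+(w-y)Q_i\quad(i\ge2).
\]
Then $S'_1\cong\Sigma$, and $Z$ misses $\Xi'\subset\{y=xK=0\}$. The derivative of the
pencil $S'_\mu$ at $\mu=1$ is the section
\begin{equation}\label{eq:KS}
(-xK+yQ_1,\;yQ_2,\dots,\;yQ_{r-3})\in\H^0(\N_{\Sigma/\PP^{r-1}}).
\end{equation}

The obstruction to extending $\O(Z)$ is a linear functional on
$\H^0(\N_{\Sigma/\PP^{r-1}})$. It is not zero, because the image of this space in
$\H^1(T_\Sigma)$ is the annihilator of $c_1(H)$ and $Z$ is not proportional to $H$. The
sections $(yQ_1,\dots,yQ_{r-3})$ span the space as $y$ and the $Q_i$ vary. So for
general choices the functional does not vanish on \eqref{eq:KS}. This gives (2), using
\eqref{eq:trans} and $\N_{Z/\Sigma}=\O(-2)$.

As $\N_Z$ has no cohomology, the relative Hilbert scheme is \'etale at $\{Z\}$ over the
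space of all forms $(Q,K,G_i)$. The nearby curves miss $\Xi'$ and have degree zero
under $\pi'$, so each lies in some $S'_\mu$. Smoothness of $S'_\mu$, (2) and (3) are
open conditions. The Picard lattice of the very general surface so obtained embeds in
$\Pic\Sigma$ and contains $H$ and $Z$, which gives (1). There are only countably many
$e$ to consider.\qed

\subsection{}\label{ss:config}From now on $X_0$ is very general as in
Lemma~\ref{lem:rational}. The Picard lattice in (1) has discriminant
$-(e^2+4\gamma-4)$, so the $\mu_e$ are distinct, as are the $\lambda_e$. In particular
the $Z_e$ are pairwise disjoint.

Let $S=S_\lambda$ be a smooth member of the first pencil. The curve
\[
F_e:=S\cap S'_{\mu_e}
\]
is cut on either surface by the hyperplane $\lambda x=\mu_ey$. It has arithmetic genus
$\gamma$ and, by (3), at most one node. Since its dualizing sheaf $\O(1)$ is globally
generated, that node cannot disconnect it. So $F_e$ is integral. The $F_e$ miss
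$\Theta$, and two of them meet only in $S\cap\{x=y=0\}\subset\Xi$.

The set $Z_e\cap S$ lies in $F_e\setminus\Xi$ and has at most $e$ points. Let $A_e$ be
the subset where $Z_e$ crosses $S$ transversally. Since $\pi=\mu_ey/x$ on $Z_e$,
condition (3) shows that
\begin{equation}\label{eq:Ae}
|A_e|\ge e-2 .
\end{equation}
The points of $A_e$ are smooth on $F_e$, because $Z_e$ meets $F_e$ there with
multiplicity one in $S'_{\mu_e}$.

\begin{lem}\label{lem:log}
Let $L$ be a transverse line bundle on $S$. On the set of smooth connected curves
$C=\{\sigma=0\}\in|L|$ which miss $\Xi$, the $1$-form $\ob$ is given by
\[
\tau\longmapsto\sum_{\xi\in\Xi}c_\xi\,\frac{\tau(\xi)}{\sigma(\xi)},
\qquad\tau\in\H^0(L)/\Co\sigma .
\]
Here $c_\xi$ is a non-zero constant times $\Phi(\xi)$. As $\Phi$ varies, $(c_\xi)$ takes
all values with $\sum c_\xi=0$.
\end{lem}

\subsection{Proof:}By \eqref{eq:G}, the normal sequence of $S\subset X_0\subset P$ is,
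away from $\Xi$, the Koszul sequence
\begin{equation}\label{eq:koszul}
0\to\O_S\to\O_S(1)\oplus\O_S(b-1)\xrightarrow{(Q,x)}\I_\Xi(b)\to0 .
\end{equation}
So the image of $\ob(C)$ in $\H^1(\N_{S/X_0}|_C)=\H^1(\O_C)$ is the \v Cech cocycle
$\pm\Phi/xQ$ for the covering by $\{x\ne0\}$ and $\{Q\ne0\}$. The pairing of $\ob(C)$
with $\tau\in\H^0(\N_{C/S})$ depends only on this image. Let $\omega$ be the $2$-form on
$S$ obtained by contracting the $3$-form with the generator of $\N_{S/X_0}$. Then $\tau$
corresponds to the differential $\Res_C(\tau\omega/\sigma)$. Hence, up to a fixed
constant, the pairing is the sum of the residues of
\[
\frac{\Phi\,\tau\,\omega}{x\,Q\,\sigma}
\]
at the points $x=\sigma=0$. The global residue theorem \cite[Ch.~5]{GH}, applied to the
divisors $\{x=0\}$ and $\{Q\sigma=0\}$, converts this into a sum over $\Xi$. We get the
stated formula, with $c_\xi$ a fixed multiple of $\Res_\xi(\Phi\omega/xQ)$.

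Since $\Xi$ is reduced, this residue is a non-zero multiple of $\Phi(\xi)$. The residues
sum to zero. Finally \eqref{eq:koszul} gives $h^1(\I_\Xi(b))\le h^2(\O_S)=1$, so they
satisfy no other relation.\qed

\section{Interpolation on K3 surfaces}\label{sec:interp}

\subsection{}\label{ss:L}Let $S\subset\PP^\gamma$ be a smooth K3 surface of degree
$2\gamma-2$, where $3\le\gamma\le5$, and let $k=\gamma+2$. Let $R\subset S$ be a smooth
rational curve of degree at least $3$. Fix $n\ge10$ and set
\[
L:=\O_S(R+nH),\qquad\delta:=L\cdot H\geq40,\qquad U:=\H^0(L(-H)).
\]
For $j\ge1$ the divisor $R+jH$ is nef and big, so it has no higher cohomology. By
Castelnuovo--Mumford regularity $R+2H$ is globally generated, and $L$ is very ample.
The Hodge index theorem gives $L^2\le\delta^2/4$, and therefore
\begin{equation}\label{eq:h0}
h^0(L)\le\delta^2/8+2 .
\end{equation}
The singular members of $|L|$ form a hypersurface of degree $3L^2+24\le\delta^2$.

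Suppose $D$ is a basis for $U$. Then $L(-H)\otimes\I_D$ has no cohomology. So
$L\otimes\I_D$ is $0$-regular, and hence globally generated. Moreover, for every
hyperplane section $F$ which misses $D$,
\begin{equation}\label{eq:restrict}
\H^0(L\otimes\I_D)\xrightarrow{\ \sim\ }\H^0(F,L).
\end{equation}
We also recall that, on an integral curve of arithmetic genus $\gamma$, a line bundle is
globally generated if its degree is at least $2\gamma$ and very ample if its degree is
at least $2\gamma+1$.

\medskip

Now suppose that we are given:
\begin{enumerate}
\item[(i)] a set $\Theta$ of $k$ points of $S$ lying in a hyperplane, and a set $B_0$
disjoint from it, such that $B_0\cup\Theta$ is a basis for $U$;
\item[(ii)] integral hyperplane sections $F'$ and $F''$ which miss $B_0\cup\Theta$, and
finite sets $A'\subset F'\setminus F''$ and $A''\subset F''\setminus F'$ of smooth
points of these curves;
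\item[(iii)] a finite set $E\subset S$, such that
\[
|A'|\ge\delta^2\qquad\text{and}\qquad|A''|>3\delta^2+|E\setminus F''| .
\]
\end{enumerate}

\begin{prop}\label{prop:circuit}
There are non-empty sets $B'\subset A'$ and $B''\subset A''$ such that, with
$B:=B_0\cup B'\cup B''$,
\begin{enumerate}
\item $B\cup\Theta$ is a circuit for $\H^0(L)$;
\item the general member of $|L\otimes\I_B|$ is smooth and connected, and misses
$E\setminus B$.
\end{enumerate}
\end{prop}

\subsection{Proof:}Let $f'$ and $f''$ be the linear forms defining $F'$ and $F''$.

\medskip
\emph{The choice of $B'$.} For $p\in B_0$, let $v_p\in U$ be the section, unique up to
scalars, which vanishes at all points of $B_0\cup\Theta$ except $p$. It does not vanish
identically on $F'$. Otherwise the product of $v_p/f'$ with a linear form through $p$
would be a non-zero element of $U(-B_0-\Theta)$. The same argument, with a linear form
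through $\Theta$, shows that no non-zero element of the $k$-dimensional space $U(-B_0)$
vanishes on $F'$. So each of these sections has at most $\delta$ zeros on $F'$.

Choose $k$ points of $A'$ independently and uniformly at random. Taking them one at a
time, we see that they fail to be a basis for $U(-B_0)$ with probability at most
$k/\delta$. A given $v_p$ vanishes at all of them with probability at most
$\delta^{-k}$. Since $|B_0|\le\delta^2$ and $k/\delta+\delta^{2-k}<1$, there is a choice
$B'$ for which none of these events occurs.

Thus $B_1:=B_0\cup B'$ is a basis for $U$. For $p\in B_1$, let $w_p\in U$ vanish at all
points of $B_1$ except $p$. We claim that
\begin{equation}\label{eq:wp}
\text{no $w_p$ vanishes at every point of $\Theta$.}
\end{equation}
For $p\in B'$ this holds because $w_p$ vanishes on $B_0$. For $p\in B_0$, such a $w_p$
would be a multiple of $v_p$, and then $v_p$ would vanish on $B'$.

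Set $V:=\H^0(L\otimes\I_{B_1})$. Evaluation
\[
\ev\colon V\to\Co^\Theta
\]
is surjective. Indeed, $B_0\cup\Theta$ is independent for $f'U\subset\H^0(L)$, and $B'$
is independent for $\H^0(L\otimes\I_{B_0\cup\Theta})\cong\H^0(F',L)$ because
$\delta-k>2\gamma-2$. So $B_1\cup\Theta$ is independent for $\H^0(L)$.

\medskip
\emph{The conditions on $B''$.} Put $\ell:=\delta-2\gamma$. By \eqref{eq:restrict},
$V\cong\H^0(F'',L)$ has dimension $\ell+k-1$. Since $L\otimes\I_{B_1}$ is globally
generated, the general member of $\PP(V)$ is smooth and misses $E\setminus B_1$. So the
members which are singular, or which meet $E\setminus(F''\cup B_1)$, lie on a
hypersurface
\[
\Delta\subset\PP(V),\qquad\deg\Delta\le\delta^2+|E\setminus F''| .
\]
Let $V_0:=\ker(\ev)$, which has dimension $\ell-1$. For $q\in\Theta\cup B_1$ define
\[
V_q:=\begin{cases}
V(-(\Theta\setminus q))&\text{if }q\in\Theta,\\
\ev^{-1}\bigl(\Co\cdot(f''w_q)|_\Theta\bigr)&\text{if }q\in B_1 .
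\end{cases}
\]
By \eqref{eq:wp}, every $V_q$ has dimension $\ell$. Call a set $D\subset A''$ of at most
$\ell$ points \emph{admissible} if
\begin{enumerate}
\item[(a)] $\PP(V(-D))\not\subset\Delta$;
\item[(b)] $D$ is independent for every $V_q$;
\item[(c)] every subset of $D$ with at most $\ell-1$ points is independent for $V_0$.
\end{enumerate}

\medskip
\emph{The choice of $B''$.} The empty set is admissible. Let $D$ be admissible with
$|D|<\ell$. We count the points $z\in A''\setminus D$ for which $D\cup\{z\}$ is not.

The line bundle $L(-D)$ on $F''$ has degree at least $2\gamma+1$. So distinct points $z$
define distinct hyperplanes of $\PP(V(-D))$, and at most $\deg\Delta$ of them violate
(a).

Each condition in (b) and (c) requires $z$ not to be a base point of a non-zero space
$V'$. Here $V'$ is $V_q(-D)$, or $V_0(-D)$ if $|D|\le\ell-2$, or
$V_0(-(D\setminus q))$ with $q\in D$ if $|D|=\ell-1$. There are at most
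$k+|B_1|+\ell=h^0(L)+1$ such spaces. Each lies in $\H^0(F'',L')$ for a line bundle $L'$,
namely $L(-D)$ or $L(-(D\setminus q))$, and satisfies
\[
\dim V'\ge\deg L'+1-\gamma-k .
\]
If $V'$ has $j$ base points in $A''\setminus D$, then $\dim V'\le\deg L'-j+1$. Hence
$j\le\gamma+k\le12$.

By \eqref{eq:h0}, the number of excluded points, including those of $D$, is at most
\[
\delta+\bigl(\delta^2+|E\setminus F''|\bigr)+12\bigl(\delta^2/8+3\bigr)
\le3\delta^2+|E\setminus F''|<|A''| .
\]
So $D$ can be enlarged, and we arrive at an admissible set $B''$ of $\ell$ points.

\medskip
\emph{Verification.} The set $B\cup\Theta$ has $h^0(L)+1$ points. Let $\sigma\in\H^0(L)$
vanish at all of them except possibly $q$. We must show that $\sigma=0$. For
$q\in\Theta$ this is (b), and for $q\in B''$ it is (c). For $q\in B_1$, write
$\sigma=s+cf''w_q$ with $s\in V$ and $c\in\Co$. Then $s$ lies in $V_q$ and vanishes on
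$B''\subset F''$. So $s=0$ by (b), and $c=0$ by \eqref{eq:wp}. This proves (1).

By (a), the general member of $\PP(V(-B''))$ is smooth and misses
$E\setminus(F''\cup B_1)$. It is connected because $L$ is ample. It misses
$(E\cap F'')\setminus B''$ because $V(-B'')\cong\H^0(F'',L(-B''))$ and this line bundle
has degree $2\gamma$. This proves (2).\qed

\section{The lower bound}\label{sec:lower}

\begin{thm}\label{thm:lower}
Let $n\ge10$ and $d\ge6400n^2$. A general threefold of any of the four types in
Theorem~\ref{thm:main} contains at least
\[
\Bigl(\frac{d}{6400\,n^2}\Bigr)^{n^3}
\]
isolated curves of degree $d$ whose genus lies between $2n^3$ and $12n^3$.
\end{thm}

\subsection{Proof:}We work on the threefold $X_0$ of \ref{ss:config}. For $1\le j\le n$
let $S^j$ be the member of the first pencil containing $R_{j+2}$, and set
\[
L_j:=\O_{S^j}(R_{j+2}+nH),\qquad\delta_j:=L_j\cdot H,\qquad U_j:=\H^0(L_j(-H)).
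\]
Since $H$ extends along the pencil, $L_j$ is transverse. By Riemann--Roch,
\begin{equation}\label{eq:numbers}
\delta_j\le10n,\qquad 2n^2<h^0(L_j)\le6n^2,\qquad
n^2\le\dim U_j-k\le\delta_j^2 .
\end{equation}
Put $m:=\lfloor\sqrt d/3\rfloor$, so that $m\ge\sqrt d/4\ge20n\ge2\delta_j$. Call the
$m$ curves $Z_e$ with $m+2\le e\le2m+1$ \emph{short}. Their total degree is at most
$2m^2$.

\medskip
\emph{The choices.} Fix $j$ and use the notation of \ref{ss:config} on $S^j$. The set
$\Theta$ lies in the hyperplane $x=0$. It is independent for $U_j$, because it misses
$R_{j+2}$ and $n-1\ge k-1$. We complete it to a basis $B_0^j\cup\Theta$ for $U_j$, one
point at a time, using points of the sets $A_e$ with $Z_e$ short.

At each step take a non-zero section in $U_j$ which vanishes at the points already
chosen. Any point where it does not vanish can be added. The section vanishes
identically on at most $\delta_j$ of the curves $F_e$, and it has at most $\delta_j$
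zeros on each of the others. By \eqref{eq:Ae} there are at least $(m-\delta_j)^2$
possibilities. With $s=\dim U_j-k$, the number of sets $B^j_0$ is therefore at least
\[
\frac{(m-\delta_j)^{2s}}{s!}\ge\Bigl(\frac{m-\delta_j}{\delta_j}\Bigr)^{2s}
\ge\Bigl(\frac m{20n}\Bigr)^{2n^2}\ge\Bigl(\frac d{6400\,n^2}\Bigr)^{n^2}.
\]
It suffices to produce a different isolated curve from each $n$-tuple
$(B_0^1,\dots,B_0^n)$.

\medskip
\emph{The rational components.} Given an $n$-tuple, let $Z$ be the union of the short
curves which meet some $B_0^j$, the curve $Z_{m^2}$, and one further curve $Z_f$, where
$f$ is determined by
\[
\deg Z+\sum_j\delta_j=d .
\]
Then $f\ge9m^2-3m^2-10n^2\ge5m^2$. The curve $Z$ is smooth and $\H^0(\N_Z)=0$.

On $S^j$ apply Proposition~\ref{prop:circuit} with
\[
(F',A')=(F_{m^2},A_{m^2}),\qquad(F'',A'')=(F_f,A_f).
\]
Take for $E$ the union of $\Xi$ with all the points where $S^j$ meets a short curve,
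$Z_{m^2}$ or $Z_f$. Hypothesis (ii) of \ref{ss:L} holds by \ref{ss:config}. Hypothesis
(iii) holds because $\delta_j^2\le m^2/4$ and $|E\setminus F''|\le3m^2+18$. We obtain a
set $B^j\subset Z\cap S^j$ such that $B^j\cup\Theta$ is a circuit for $\H^0(L_j)$. After
trivializing $L_j$ at these points, we can write the corresponding relation as
\begin{equation}\label{eq:relation}
\sum_{\xi\in\Theta}a_\xi\,\tau(\xi)=\sum_{p\in B^j}u_p\,\tau(p)
\qquad\text{for all }\tau\in\H^0(L_j),
\end{equation}
with all $a_\xi$ and $u_p$ non-zero. Let $W_j:=\H^0(L_j\otimes\I_{B^j})$. The functions
$y_\xi(\sigma):=a_\xi\sigma(\xi)$ identify $W_j$ with the hyperplane $\sum y_\xi=0$ in
$\Co^\Theta$.

\medskip
\emph{The remaining components.} Let $\Phi$ be general among the forms of degree $b$
which vanish on $\Xi\setminus\Theta$. By Lemma~\ref{lem:log}, the vector
$c=(c_\xi)_{\xi\in\Theta}$ attached to $S^j$ is a general point of the same hyperplane.
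Let $\sigma_j\in W_j$ be the section with $y_\xi(\sigma_j)=c_\xi$, and let $C_j$ be its
divisor. As $\sigma_j$ is general in $W_j$, the curve $C_j$ is smooth and connected,
misses $\Xi$, meets $Z$ exactly in $B^j$, and meets the union of all the short curves
exactly in $B_0^j$. There are finitely many $n$-tuples, so one $\Phi$ serves for all of
them.

By Lemma~\ref{lem:log} and \eqref{eq:relation}, the obstruction form $\eta_j$ on $|L_j|$
has at $\{C_j\}$ the value
\begin{equation}\label{eq:stress}
\tau\longmapsto\sum_{p\in B^j}u_p\,\tau(p).
\end{equation}
Its restriction to $\PP(W_j)$ is $\sum_\xi c_\xi\,d\log y_\xi$. This vanishes at $y=c$,
with Hessian induced by the quadratic form $-\sum_\xi dy_\xi^2/c_\xi$ on $\Co^\Theta$.
That form is non-degenerate, and the orthogonal complement of the isotropic vector $c$
is $W_j$. So the induced form on $W_j/\Co c$ is non-degenerate, and the zero is simple.

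\medskip
\emph{Smoothing.} The $C_j$ lie in distinct fibers of $\pi$, so $C=\bigcup C_j$ is
smooth. We check the assumptions of \ref{ss:glue} for $C$ and $Z$, with
$B=\bigcup B^j$ and $M=\prod\PP(W_j)$. By \eqref{eq:trans}, $\Hilb X_0$ is $\prod|L_j|$
near $\{C\}$, which gives (i). At $p\in B^j$ the curve $Z$ crosses $S^j$ transversally,
so $\epsilon_p$ is the functional $\tau\mapsto\tau(p)$. Since $B^j$ is independent for
$\H^0(L_j)$, this gives (ii). Assumption (iii) follows from \eqref{eq:stress} and the
computation of the Hessian.

The nodal curve $Y=C\cup Z$ has degree $d$. It is connected, because every $C_j$ meets
$Z_f$ and every component of $Z$ meets some $C_j$. The genus of $C_j$ is $h^0(L_j)-1$,
and $|B^j|<h^0(L_j)$. So by \eqref{eq:numbers} the arithmetic genus of $Y$ lies between
$2n^3$ and $12n^3$. By Proposition~\ref{prop:glue}, $Y$ deforms to a smooth connected
curve $Y_t$ in the smooth locus of $X_t$, with $\H^0(\N_{Y_t/X_t})=0$. The curve $Y$
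determines the $n$-tuple, so for small $t\ne0$ the curves $Y_t$ are all distinct.

Finally, the scheme of pairs consisting of a complete intersection of the given type
and a curve of this kind in its smooth locus is separated, \'etale and of finite type
over the space of equations. Its general fiber therefore has at least as many points as
the fiber over $X_t$.\qed

\section{The upper bound}\label{sec:upper}

\begin{lem}\label{lem:genus}
Let $X\subset\PP^r$ be a smooth threefold with trivial canonical bundle. An isolated
curve $C\subset X$ of degree $d$ has genus $g\le1+\sqrt6\,d^{3/2}$.
\end{lem}

\subsection{Proof:}The bundle $\N=\N_{C/X}$ has slope $g-1$. It is semistable, since a
line subbundle of larger degree would have a section. With $s=\lfloor\sqrt{6d}\rfloor$
we have
\[
h^0(\O_X(s))\ge\binom{s+3}3>sd+1\ge h^0(\O_C(s)).
\]
So some non-zero section of $\O_X(s)$ vanishes along $C$, say to order $j\ge1$. It gives
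a non-zero section of $\Sym^j\N^\vee\otimes\O_C(s)$. In characteristic zero this bundle
is semistable, so its slope $sd-j(g-1)$ is non-negative.\qed

\begin{thm}\label{thm:upper}
For every projective variety $X\subset\PP^r$ there is a constant $a$ such that at most
$(2d)^{a(d+g)}$ smooth connected curves of degree $d$ and genus $g$ are isolated points
of $\Hilb X$. The constant depends only on $r$ and on a bound $b$ for the degrees of
equations defining $X$.
\end{thm}

\subsection{Proof:}Choose coordinates $x_0,\dots,x_r$ so that $(x_0:x_1:x_2)$ maps each
of these finitely many curves birationally onto a nodal plane curve which misses
$(0:0:1)$. Let $\mathcal V$ be the variety of forms $f(x_0,x_1,x_2)$ of degree $d$,
monic in $x_2$, which define integral nodal curves of geometric genus $g$. It has pure
dimension $\nu=3d+g-1$, and its degree is the number of such curves through $\nu$
general points.

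By \cite[Thm.~1.6]{FM} this number is a sum over labeled floor diagrams. These are
graphs on $d$ ordered vertices with $d+g-1$ edges, each of weight less than $d$. A
diagram contributes the product of the squares of its weights times its number of
markings, which is at most $\nu!$. Hence
\begin{equation}\label{eq:severi}
\deg\mathcal V\le d^{5(d+g)}\,\nu!\,.
\end{equation}

For $f\in\mathcal V$, let $\Gamma_f$ be the normalization of $\{f=0\}$ and let
$f_0,f_1,f_2$ be the partial derivatives of $f$. They generate the conductor ideal. So
$z\mapsto(zf_0,zf_1,zf_2)$ identifies $\H^0(\Gamma_f,\O(1))$ with the space of triples
$(A_0,A_1,A_2)$ of forms of degree $d$, without the term $x_2^d$, such that
\begin{equation}\label{eq:linear}
A_if_j\equiv A_jf_i\pmod f .
\end{equation}
This space has dimension at most $d+1$. A lifting of $\Gamma_f\to\PP^2$ to a morphism
$\Gamma_f\to X$ is thus the same as $r-2$ such triples $A^3,\dots,A^r$ satisfying
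\begin{equation}\label{eq:nonlinear}
G(x_0f_2,\,x_1f_2,\,x_2f_2,\,A^3_2,\dots,A^r_2)\equiv0\pmod f
\end{equation}
for each defining equation $G$ of $X$. Let $\mathcal S\subset\mathcal V\times\Co^\rho$
be the set of solutions, where $\rho\le3r(d+2)^2$ is the number of coefficients of the
triples.

Each of our curves $C$ gives a point of $\mathcal S$, and this point is isolated. To see
this, take a holomorphic disk in $\mathcal S$ through it. The nodal curves over the disk
have a simultaneous normalization. The sections $z=A_i/f_i$ are holomorphic on it, since
along the preimage of a node $A_i$ vanishes and some $f_i$ vanishes to order exactly
one. We obtain a family of maps to $X$ which are embeddings near the center. Their
images all equal $C$, so the disk is constant.

It remains to bound the number of components of $\mathcal S$. We use B\'ezout's
inequality \cite[Ex.~12.3.1]{Fu}: on a variety of degree $D$ and dimension at most $s$,
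any set of equations of degree at most $b$ defines a locus whose components have total
degree at most $Db^s$. Embed $\mathcal V\times\Co^\rho$ by the monomials of bidegree at
most $(2d,1)$. Its degree is then $\binom{\rho+\nu}{\nu}(2d)^\nu\deg\mathcal V$.
Division by the monic polynomial $f$ shows that, in this embedding, the equations
\eqref{eq:linear} are linear and the equations \eqref{eq:nonlinear} have degree at most
$b$. The former define a locus of dimension at most $\nu+r(d+1)$. So $\mathcal S$ has at
most
\[
\binom{\rho+\nu}{\nu}\,(2d)^\nu\,b^{\,\nu+r(d+1)}\deg\mathcal V
\]
components. Since $g\le d^2$, the result follows from \eqref{eq:severi}.\qed

\section{Applications}\label{sec:appl}

We now combine the two bounds. Unless otherwise stated, $X$ is a general threefold of
one of the four types.

\subsection{Proof of Theorem~\ref{thm:main}:}For $d\ge1600^2$ take
$n=\lfloor\sqrt d/160\rfloor$. Then $n\ge10$ and $n\ge\sqrt d/176$, and
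Theorem~\ref{thm:lower} gives
\[
N(d)\ge4^{n^3}\ge\exp\bigl(10^{-7}d^{3/2}\bigr).
\]
The upper bound, for any smooth projective threefold with trivial canonical bundle,
follows by summing Theorem~\ref{thm:upper} over the genera allowed by
Lemma~\ref{lem:genus}.\qed

\subsection{Example:}If the genus is restricted, the two bounds have the same order. Let
$N(d,\le g)$ count the isolated curves of degree $d$ and genus at most $g$. For
$g\ge12000$ and $d\ge1250\,g^{2/3}$, Theorem~\ref{thm:lower} with
$n=\lfloor(g/12)^{1/3}\rfloor$ gives
\[
N(d,\le g)\ge\Bigl(\frac d{1250\,g^{2/3}}\Bigr)^{g/16}.
\]
Together with Theorem~\ref{thm:upper}, this shows that for each $\epsilon>0$ there are
constants $c_\epsilon,c>0$ such that
\[
c_\epsilon\,g\log d\le\log N(d,\le g)\le c\,g\log d
\]
whenever $d$ is large and $d\le g\le d^{3/2-\epsilon}$.

\subsection{Example:}The bounds also locate the genus of a typical isolated curve. By
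Theorem~\ref{thm:upper} there is a constant $c'>0$ such that, for large $d$, at most
$N(d)^{1/2}$ of the isolated curves of degree $d$ have genus below $c'd^{3/2}/\log d$.
All the others satisfy
\[
c'\,\frac{d^{3/2}}{\log d}\le g\le1+\sqrt6\,d^{3/2}.
\]
In contrast, the hypothesis $\H^1(\N_{C/\PP^r})=0$ of \cite{CK} and \cite{Kn2} forces
$g\le5d+1$ by Riemann--Roch. So at most $\exp(O(d\log d))$ isolated curves of degree $d$
satisfy it, and these form a vanishing proportion of the total.

\end{document}
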